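\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MT}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathrm{K}_2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title[The $C_1^2$-property for $p$-adic function fields]{A short proof of Kato and Kuzumaki's properties for the Milnor $\K$ of $p$-adic function fields}
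\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a function field in one variable over a $p$-adic field, and let $Z\subset\mathbb{P}^n_K$ be a hypersurface of degree $d\leq n$. We show that $\K(K)$ is generated by the norms from the closed points of $Z$. This statement contains both main theorems of Izquierdo and Lucchini Arteche on the subject, which assume either that $d^2\leq n$ or that the underlying curve has a point over an unramified extension. The proof uses no Poitou--Tate duality over $K$, no computation of Tate--Shafarevich groups and no desingularization.

\medskip
\textbf{MSC Classes:} 11E76, 11G20, 12G05, 12J10, 14G27, 19F05.
\end{abstract}

\maketitle

\section{Introduction}

The properties $C_i^q$ were introduced in 1986 by Kato and Kuzumaki (\cite{KK}), in an attempt to read the cohomological dimension of a field off its hypersurfaces of low degree. Given a scheme $Z$ of finite type over a field $K$, write $N_q(Z/K)$ for the subgroup of the Milnor group $\mathrm{K}_q(K)$ generated by the norms from all finite extensions $M/K$ with $Z(M)\neq\emptyset$. Property $C_i^q$ for $K$ asks that $N_q(Z/K')=\mathrm{K}_q(K')$ whenever $K'/K$ is finite and $Z\subset\mathbb{P}^n_{K'}$ is a hypersurface whose degree $d$ satisfies $d^i\leq n$.

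For perfect fields, this property was expected to be equivalent to the inequality $\mathrm{cd}(K)\leq i+q$. The examples of Merkurjev (\cite{Mer}) and of Colliot-Th\'el\`ene and Madore (\cite{CTM}) rule out such a general statement, but there are positive results for fields of arithmetic or geometric origin. Wittenberg (\cite{Wit}) obtained $C_1^1$ for $p$-adic fields and for totally imaginary number fields. Izquierdo (\cite{Izq}) settled the case of complex function fields, and Gambardella and Kartas (\cite{GK}) recently treated iterated Laurent series over those fields.

This article deals with the function field $K$ of a smooth projective curve $C$ over a $p$-adic field $k$, a field of cohomological dimension $3$. The closest earlier work is that of Izquierdo and Lucchini Arteche (\cite{ILA}). Their Main Theorem 1 states that $K$ is $C_2^2$. Their Main Theorem 2 states that $N_2(Z/K)=\K(K)$ for hypersurfaces of degree $d\leq n$, provided that $C(k^{\mathrm{nr}})\neq\emptyset$. Gambardella (\cite{Gam}) has given analogues over higher local fields, and Gambardella and Shaw (\cite{GS}) have studied the classes that come from the constant field. We give a short proof of the following statement.

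\begin{MT}
Let $K$ be the function field of a curve over a $p$-adic field. Then $N_2(Z/K)=\K(K)$ for every hypersurface $Z\subset\mathbb{P}^n_K$ of degree $d$ with $1\leq d\leq n$.
\end{MT}

\noindent A finite extension of $K$ is a field of the same kind, so $K$ is $C_1^2$. Since $d\leq d^2$, it is also $C_2^2$, which is the first theorem of \cite{ILA}. The second one follows as well, and its hypothesis on $C$ turns out to be unnecessary. To our knowledge, this last point is new.

\subsection*{Ideas of the proof}
By a Sylow argument, we may work modulo the norms from a single cyclic extension $L/K$ of prime degree $\ell$. The quotient $B(K)$ of $\K(K)$ by these norms embeds in $H^3(K,\Z/\ell)$. Whereas \cite{ILA} localizes at the closed points of $C$, we localize at the closed points of a normal model of $C$ over $\cO_k$. Given $\xi\in B(K)$, the argument runs as follows.
\begin{enumerate}
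\item \emph{Points.} The hypersurface $Z$ has a point over every henselian field with pro-$\ell$ Galois group, trivial inertia and pseudo-algebraically closed residue field.
\item \emph{Local solutions.} Apply (1) to the fixed field of one well-chosen automorphism. By compactness, there is a model at each closed point of which $\xi$ is a sum of norms from $Z$.
\item \emph{Reciprocity.} The obstruction to gluing these local solutions consists of finitely many elements of $\F_\ell$, indexed by components of special fibres.
\item \emph{Conclusion.} Apply (1) to several randomly chosen automorphisms. This gives further points of $Z$, to which all the obstructions can be moved and where they cancel.
\end{enumerate}

In this way we avoid Poitou--Tate duality for motivic complexes and the Tate--Shafarevich computations that form the core of \cite{ILA}. We also do without regular models, the theorems of Hironaka and Gabber--de Jong, Wittenberg's results over $p$-adic fields, the approximation of local points, and a separate treatment of ramified extensions of $k$. The main inputs that do not appear in \cite{ILA} are two general results of field theory: Kuhlmann's Ax--Kochen--Ershov principle and Jarden's description of random Galois automorphisms. Section \ref{sec prel} states the results we quote, and Section \ref{sec proof} contains the proof.

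Several ideas are borrowed. The use of Euler characteristics and their d\'evissage come from \cite{ELW} and \cite{Wit}. Step (1) is a special case of Theorem C of \cite{GK}, which builds on \cite{Kar}; we include a short proof along the same lines. The cohomological description of $B(K)$ is the one used for Proposition 3.3 of \cite{ILA}. The exact sequence behind Step (3) is a variant of Kato's Hasse principle (\cite{Kat86}) and of the Mayer--Vietoris sequence of Harbater, Hartmann and Krashen (\cite{HHK}), and we were guided to it by Ducros's description of $H^3$ in terms of harmonic cochains (\cite{Duc}). Finally, auxiliary points in general position are used to remove global obstructions in \cite{KS}, \cite{Izq} and \cite{ILA}.

\section{Notation and preliminaries}\label{sec prel}

\subsection*{The fields under study}
We fix primes $p$ and $\ell$, possibly equal, a $p$-adic field $k$ with ring of integers $\cO_k$, and a finitely generated extension $K/k$ of transcendence degree $1$. Except in \S\ref{sec end}, we assume that $k$ contains a primitive $\ell$-th root of unity, and we use it to identify all twists of $\Z/\ell$. The absolute Galois group of a field $F$ is denoted by $G_F$, and we set $H^q(F):=H^q(F,\Z/\ell)$. Functors on fields are extended additively to finite products of fields. For a projective scheme $X$ over a field, $\chi(X)$ denotes the Euler characteristic of $\cO_X$.

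\subsection*{Milnor $K$-theory and Galois cohomology}
Let $F$ be an algebraic extension of $K$.
\begin{enumerate}[label=(F\arabic*),series=facts]
\item\label{BK} The norm residue map $\mathrm{K}_q(F)/\ell\to H^q(F)$ is bijective. The \'etale motivic complex $\Z(2)$ satisfies $H^2(F,\Z(2))=\K(F)$, with corestriction corresponding to the norm, and $H^3(F,\Z(2))=0$. See \cite{HW}.

\item\label{WA} Let $F_1,\dots,F_r$ be the henselizations of $F$ at distinct discrete valuations. By weak approximation, $F^\times\to\prod_i F_i^\times/F_i^{\times\ell}$ is onto. Hence, for $q\geq1$, so are $\mathrm{K}_q(F)\to\bigoplus_i\mathrm{K}_q(F_i)/\ell$ and $H^q(F)\to\bigoplus_iH^q(F_i)$.

\item\label{CD} The algebraic extensions of $\bar kK$, of $k^{\mathrm{nr}}K$ and of $K$ have cohomological dimension at most $1$, $2$ and $3$ respectively. In particular, $\Cor:H^3(F')\to H^3(F)$ is onto for every finite extension $F'/F$. See I.3.3, II.3.3 and II.4 in \cite{Ser}.

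\item\label{Kato} Suppose that $F$ is henselian for a discrete valuation with uniformizer $\varpi$, and that its residue field $\kappa$ is a global field of characteristic $p$ or the henselization of such a field at a place. Then
\[\Br(\kappa)[\ell]\cong\Br(\cO_F)[\ell]\longrightarrow H^3(F),\qquad\alpha\longmapsto\alpha\cup(\varpi),\]
is bijective. For $\ell\neq p$ this follows from the usual residue sequence. For $\ell=p$ it follows from Theorem 3 of \cite{Kat82}, because $[\kappa:\kappa^p]=p$; see also \S1 of \cite{Kat86}.
\end{enumerate}

\subsection*{Tame fields and PAC fields}
A henselian valued field is \emph{tame} if each of its finite extensions is defectless, has separable residue extension, and has ramification index prime to the residue characteristic exponent. A field is \emph{pseudo-algebraically closed} (PAC) if every geometrically integral variety over it has a rational point.
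\begin{enumerate}[resume*=facts]
\item\label{AKE} Let $\Omega'/\Omega$ be an extension of valued fields with $\Omega$ tame. If the value group and the residue field of $\Omega$ are existentially closed in those of $\Omega'$, then $\Omega$ is existentially closed in $\Omega'$ (Theorem 1.4 of \cite{Kuh}). In particular, an $\Omega$-variety with an $\Omega'$-point then has an $\Omega$-point. The condition on value groups holds whenever that of $\Omega$ is divisible and non-zero, by the model completeness of such ordered groups.

\item\label{PAC} Infinite algebraic extensions of $\F_p$ are PAC, and so are algebraic extensions of PAC fields. A PAC field is existentially closed in each of its regular extensions. See 11.2.4, 11.2.5 and 11.3.5 in \cite{FJ}.

\item\label{Jarden} Let $\kappa$ be a global field and let $r\geq1$. For Haar-almost all $r$-tuples in $G_\kappa$, the closed subgroup that they generate is free profinite of rank $r$, and its fixed field is PAC. See 18.5.6 and 18.6.1 in \cite{FJ}.
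\end{enumerate}

\subsection*{Models and branches}
A \emph{model} of $K$ is a normal, integral, flat, projective $\cO_k$-scheme $\cC$ with function field $K$. Normalizing closures of graphs shows that the models form a cofiltered system, and that each $f\in K$ defines a morphism to $\mathbb{P}^1$ on some model.

Let $Y$ be the special fibre of a model $\cC$. The letters $P$ and $\eta$ always denote closed points and generic points of $Y$. For $y\in Y$, let $K_y$ be the fraction field of the henselization $\cO^h_{\cC,y}$. A \emph{branch} $\wp$ at $P$ is a height one prime of $\cO^h_{\cC,P}$ containing $p$, and $K_\wp$ is the henselization of $K_P$ at $\wp$. All these fields are algebraic over $K$.

Each branch lies over some $\eta$. The branches over $\eta$ correspond to the closed points of the normalization of $\overline{\{\eta\}}$, that is, to the places of the global field $\kappa(\eta)$. The extension $K_\wp/K_\eta$ is unramified, and its residue field is the henselization of $\kappa(\eta)$ at the corresponding place.

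For a finite \'etale $K$-algebra $A$ and $*\in\{P,\eta,\wp\}$, set $A_*:=A\otimes_KK_*$. When $A$ is a field, the factors of these algebras are exactly the fields attached in the same way to the normalization of $\cC$ in $A$.

\section{The $C_1^2$-property for $p$-adic function fields}\label{sec proof}

Most of this section is devoted to the following result, from which the Main Theorem is deduced in \S\ref{sec end}.

\begin{theorem}\label{key}
Assume that $\mu_\ell\subset k$. Let $L/K$ be a cyclic extension of degree $\ell$, and let $Z$ be a projective $K$-scheme with $\ell\nmid\chi(Z)$. Then
\[\K(K)=N_{L/K}(\K(L))+N_2(Z/K).\]
\end{theorem}

\subsection{Proof of Theorem \ref{key}}

\subsubsection{Step 0: The norm quotient as a subgroup of $H^3$}

For a finite product $F$ of algebraic extensions of $K$, put
\[B(F):=\K(F)/N_{F\otimes_KL/F}(\K(F\otimes_KL)).\]
This group is killed by $\ell$, and it vanishes if $F$ contains $L$. We have to show that $B(K)$ is generated by norms from finite \'etale $K$-algebras $A$ with $Z(A)\neq\emptyset$. Note that this class of algebras is stable under finite products.

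\begin{lemma}\label{BH}
There is an isomorphism $B(F)\cong\ker\big(H^3(F)\to H^3(F\otimes_KL)\big)$, compatible with restrictions and norms.
\end{lemma}

\begin{proof}
Let $J$ be the augmentation ideal of $\Lambda:=\Z[\mathrm{Gal}(L/K)]$. As $L/K$ is cyclic, we have exact sequences of $G_K$-modules
\[0\to J\to\Lambda\to\Z\to0,\qquad0\to\Z\to\Lambda\to J\to0.\]
Tensor them with $\Z(2)$. By Shapiro's Lemma and \ref{BK}, they yield
\[B(F)\cong H^3(F,J\otimes\Z(2))\cong\ker\big(H^4(F,\Z(2))\to H^4(F\otimes_KL,\Z(2))\big).\]
This group is killed by $\ell$, and $H^4(-,\Z(2))[\ell]\cong H^3(-)$ because $H^3(-,\Z(2))=0$. All these isomorphisms are connecting maps, so they commute with restriction and corestriction.
\end{proof}

We regard $B(F)$ as a subgroup of $H^3(F)$ from now on.

\subsubsection{Step 1: Finding points over henselian fields}

\begin{lemma}\label{dev}
Let $X$ be a projective scheme over a field, with $\ell\nmid\chi(X)$. There is an integral closed subscheme $V\subset X$ such that $\ell\nmid\chi(V')$ for every projective birational morphism $f:V'\to V$ with $V'$ integral.
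\end{lemma}

\begin{proof}
In the Grothendieck group of coherent sheaves on $X$, each sheaf is an integral combination of the $\cO_V$, with $V$ integral and contained in its support. So some $V$ satisfies $\ell\nmid\chi(V)$. Take one of minimal dimension. Then $\ell$ divides the Euler characteristic of every coherent sheaf with support of smaller dimension. This applies to $f_*\cO_{V'}/\cO_V$ and to $R^if_*\cO_{V'}$ for $i>0$, whence $\chi(V')\equiv\chi(V)\pmod\ell$.
\end{proof}

\begin{proposition}\label{points}
Let $F\subset\overline K$ be an extension of $K$ that is henselian for a non-trivial valuation with residue field $\kappa$. Let $D\subset G_F$ be a closed pro-$\ell$ subgroup. Assume that $D\to G_\kappa$ is injective and that the fixed field of its image is PAC. Then $D$ fixes pointwise a finite extension $A\subset\overline K$ of $K$ with $Z(A)\neq\emptyset$.
\end{proposition}

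\begin{proof}
Let $\Omega$ be the fixed field of $D$, with valuation ring $R$ and residue field $\lambda$. It suffices to show that $Z(\Omega)\neq\emptyset$. The inertia group of $\Omega$ is trivial, so $\overline K/\Omega$ is unramified. Hence $\Omega$ is tame, its value group is divisible, and $\lambda$ is perfect. Moreover $G_\lambda\cong D$, and $\lambda$ is PAC by \ref{PAC}.

Choose $V\subset Z_\Omega\subset\mathbb{P}^n_\Omega$ as in Lemma \ref{dev}. For a finite subset $T$ of $\Omega(V)$, let $\cV_T\subset\mathbb{P}^n_R\times_R(\mathbb{P}^1_R)^T$ be the reduced closure of the graph of the functions in $T$, and let $Y_T$ be its special fibre. In the Segre embedding, the graded pieces of the homogeneous coordinate ring of $\cV_T$ are finitely generated torsion-free $R$-modules, hence free. The two fibres therefore have the same Hilbert polynomial. By the choice of $V$, we get $\ell\nmid\chi(Y_T)$.

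Let $E_T$ be the set of points $y\in Y_T$ such that $\lambda$ is algebraically closed in $\lambda(y)$. This set is not empty. Indeed, Lemma \ref{dev} gives an integral subscheme of $Y_T$ whose normalization $W$ satisfies $\ell\nmid\chi(W)$. The algebraic closure of $\lambda$ in $\lambda(W)$ is $H^0(W,\cO_W)$. Its degree divides $\chi(W)$ and is a power of $\ell$, so it equals $1$.

The set $E_T$ is also closed in the constructible topology, since a finite extension of $\lambda$ contained in $\lambda(y)$ consists of regular functions on a dense open subset of $\overline{\{y\}}$. The $E_T$ thus form an inverse system of non-empty compact Hausdorff spaces, and we can pick a compatible family of points $y_T\in E_T$.

The union of the local rings $\cO_{\cV_T,y_T}$ contains $f$ or $f^{-1}$ for each $f\in\Omega(V)^\times$. It is therefore a valuation ring of $\Omega(V)$, and it dominates $R$. Its residue field $\bigcup_T\lambda(y_T)$ is regular over the perfect field $\lambda$. By \ref{PAC} and \ref{AKE}, the field $\Omega$ is existentially closed in $\Omega(V)$. Hence $V(\Omega)\neq\emptyset$.
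\end{proof}

\subsubsection{Step 2: Solving the problem at the closed points of a model}

Call an algebraic extension of $K$ \emph{zero-dimensional} if it is equipped with a henselian valuation ring that dominates $\cO_k$ and whose residue field is algebraic over $\F_p$. This property passes to finite extensions. It holds for the fields $K_\wp$, with their rank two valuations.

\begin{lemma}\label{zero}
Let $F$ be zero-dimensional.
\begin{enumerate}[label=\upshape(\roman*)]
\item The group $H^3(F)$ has order at most $\ell$.
\item If $L\not\subset F$, then $B(F)=H^3(F)$.
\item There is a finite extension $A/K$ with $Z(A)\neq\emptyset$ such that the norm map $B(A\otimes_KF)\to B(F)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Set $k_0:=F\cap\bar k$ and $G:=\mathrm{Gal}(\bar kF/F)=G_{k_0}$. Let $U$ and $\Gamma$ be the unit group and the value group of $\bar kF$. Since $\mathrm{cd}(\bar kF)\leq1$ and $\mathrm{cd}(G)\leq2$, the Hochschild--Serre spectral sequence gives $H^3(F)=H^2(G,(\bar kF)^\times/\ell)$. We obtain an exact sequence
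\[H^2(G,U/\ell)\to H^3(F)\to H^2(G,\Gamma/\ell).\]
The group $\Gamma$ has rational rank at most $2$ by Abhyankar's inequality, and it contains the value group $\Q$ of $\bar k$. So $\Gamma/\ell$ is $0$ or $\Z/\ell$, with trivial action. As $\Br(k_0)[\ell]$ has order at most $\ell$, so does the right-hand term.

It remains to see that the left-hand term vanishes. The module $U/\ell$ is a quotient of a direct sum of permutation $\F_\ell[G]$-modules, one for each $u\in U$, and $H^2(G,-)$ is right exact on torsion modules. By Shapiro's Lemma, $H^2(G,U/\ell)$ is thus generated by the classes $\Cor_{k'/k_0}(u\cup\alpha)$, where $k'/k_0$ is finite, $u$ is a unit of $k'F$, and $\alpha\in\Br(k')[\ell]$. Some finite unramified extension $k''/k'$ splits $\alpha$. The extension $k''F/k'F$ is unramified, and the norm between its residue fields is onto because they are algebraic over $\F_p$. By Hensel's Lemma, $u$ is the norm of a unit of $k''F$. The projection formula now gives $u\cup\alpha=0$.

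(ii) We may assume that $H^3(F)\neq0$. By (i) and \ref{CD}, the map $\Cor:H^3(LF)\to H^3(F)$ is then bijective. Since $\Cor\circ\Res=\ell=0$, the restriction is zero.

(iii) We may assume that $B(F)\neq0$, so that $L\not\subset F$ and $H^3(F)\neq0$. Let $S$ be an $\ell$-Sylow subgroup of $G_F$. It is not contained in $G_{LF}$. Nor is it contained in the inertia group $I$, because $I$ fixes $k^{\mathrm{nr}}K$ and so has cohomological dimension at most $2$. A group is never the union of two proper subgroups, so some $\tau\in S$ lies neither in $G_{LF}$ nor in $I$.

Let $D$ be the closed subgroup generated by $\tau$. It is a quotient of $\Z_\ell$ with non-trivial image in $G_F/I\subset\hat\Z$. Hence it maps isomorphically onto a copy of $\Z_\ell$, whose fixed field is an infinite algebraic extension of $\F_p$. By \ref{PAC} and Proposition \ref{points}, $\tau$ fixes a finite extension $A/K$ with $Z(A)\neq\emptyset$. The factor $AF$ of $A\otimes_KF$ is fixed by $\tau$, so it does not contain $L$. By (ii) and \ref{CD}, the map $B(AF)=H^3(AF)\to H^3(F)=B(F)$ is onto.
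\end{proof}

\begin{lemma}\label{finite}
Let $\cC$ be a model and let $\xi\in H^3(K)$. The image $\xi_P$ of $\xi$ in $H^3(K_P)$ vanishes for all but finitely many $P$.
\end{lemma}

\begin{proof}
Fix $\eta$ and a uniformizer $\varpi\in K$ at $\eta$. By \ref{Kato}, we have $\xi=\alpha\cup(\varpi)$ over $K_\eta$, with $\alpha\in\Br(\cO^h_{\cC,\eta})[\ell]$. There is a connected \'etale neighbourhood $\mathcal U\to\cC$ of $\eta$, with trivial residue extension, such that $\alpha$ comes from $\Br(\mathcal U)[\ell]$ and the equality holds over the function field of $\mathcal U$. Almost every closed point $P$ of $\overline{\{\eta\}}$ lifts to a point of $\mathcal U$ with the same residue field. For such $P$, the map $\Spec\cO^h_{\cC,P}\to\cC$ factors through $\mathcal U$. As $\Br(\cO^h_{\cC,P})=\Br(\kappa(P))=0$, we get $\xi_P=0$.
\end{proof}

\begin{proposition}\label{local}
Let $\xi\in B(K)$. There exist a model $\cC$, a finite \'etale $K$-algebra $A$ with $Z(A)\neq\emptyset$, and an element $\alpha\in\bigoplus_PB(A_P)$ such that $N_{A/K}(\alpha)=(\xi_P)_P$.
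\end{proposition}

\begin{proof}
Call a closed point $P$ of a model \emph{good} if $\xi_P$ is a norm from $B(A_P)$ for some $A$ with $Z(A)\neq\emptyset$, and \emph{bad} otherwise. By Lemma \ref{finite}, each model has finitely many bad points. A morphism of models sending $P'$ to $P$ induces an inclusion $K_P\subset K_{P'}$, so it sends bad points to bad points.

Suppose that every model has a bad point. A cofiltered limit of non-empty finite sets is non-empty, so there is a compatible family of bad points $P_\cC\in\cC$. The union of the rings $\cO_{\cC,P_\cC}$ is a valuation ring of $K$ dominating $\cO_k$, with residue field algebraic over $\F_p$. The fraction field of its henselization is $F:=\varinjlim K_{P_\cC}$, which is therefore zero-dimensional. By Lemma \ref{zero}(iii), the image of $\xi$ in $B(F)$ is a norm from $B(A\otimes_KF)$ for some $A$ with $Z(A)\neq\emptyset$. This relation already holds over some $K_{P_\cC}$, a contradiction.

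So some model has only good points. Take for $A$ the product of the algebras attached to the finitely many $P$ with $\xi_P\neq0$.
\end{proof}

\subsubsection{Step 3: A reciprocity sequence}

Fix a model $\cC$. For a finite \'etale $K$-algebra $A$, let $\Theta(A)$ be the finite set indexing the field factors $A_\theta$ of $\prod_\eta A_\eta$, and set
\[\Sigma(A):=\{\theta\in\Theta(A)\mid L\not\subset A_\theta\}.\]
A homomorphism $A\to A'$ induces maps $\Theta(A')\to\Theta(A)$ and $\Sigma(A')\to\Sigma(A)$. We write $\F_\ell[X]$ for the vector space with basis $X$.

\begin{proposition}\label{rec}
There are exact sequences
\[0\to B(A)\to\bigoplus_PB(A_P)\xrightarrow{\ \rho\ }\F_\ell[\Sigma(A)]\to0\]
in which the norm $N_{A'/A}$ corresponds to the push-forward along $\Sigma(A')\to\Sigma(A)$.
\end{proposition}

\begin{proof}
\emph{Substep 1: the sequence for $H^3(K)$.} Let $j:\Spec K\to\cC$ and $i:Y\to\cC$ be the inclusions, and set $\cF:=i^*Rj_*\Z/\ell$. By proper base change, which holds for all torsion coefficients, $H^q(Y,\cF)=H^q(K)$. The cohomology of a henselian local scheme is that of its closed point. Hence the cohomology groups of $\cF$ on $\eta$, on $\Spec\cO^h_{Y,P}$ and on a generic point $\wp$ of the latter scheme are $H^q(K_\eta)$, $H^q(K_P)$ and $H^q(K_\wp)$. With $T_P:=H^3_P(Y,\cF)$, localization and excision give exact sequences
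\begin{gather*}
H^2(K)\to\bigoplus_\eta H^2(K_\eta)\to\bigoplus_PT_P\to H^3(K)\to\bigoplus_\eta H^3(K_\eta),\\
H^2(K_P)\to\bigoplus_{\wp\text{ at }P}H^2(K_\wp)\to T_P\to H^3(K_P)\to\bigoplus_{\wp\text{ at }P}H^3(K_\wp).
\end{gather*}
In each of them, the first and last arrows are onto by \ref{WA}. Using Lemma \ref{finite}, we get a commutative diagram with exact rows:
\[\xymatrix@C=1.5pc{
0\ar[r]&\bigoplus_PT_P\ar[r]\ar@{=}[d]&H^3(K)\ar[r]\ar[d]&\bigoplus_\eta H^3(K_\eta)\ar[r]\ar[d]&0\\
0\ar[r]&\bigoplus_PT_P\ar[r]&\bigoplus_PH^3(K_P)\ar[r]&\bigoplus_\wp H^3(K_\wp)\ar[r]&0.
}\]
By \ref{Kato}, the right vertical arrow is the direct sum over $\eta$ of the maps
\[\Br(\kappa(\eta))[\ell]\to\bigoplus_v\Br(\kappa(\eta)^h_v)[\ell],\]
where $v$ runs over the places of $\kappa(\eta)$. By the Albert--Brauer--Hasse--Noether Theorem, each such map is injective, its cokernel $Q_\eta$ has order $\ell$, and each summand maps isomorphically onto $Q_\eta$. By the Snake Lemma, the middle vertical arrow is injective with cokernel $\bigoplus_\eta Q_\eta$.

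\emph{Substep 2: norms.} Apply Substep 1 to the normalization of $\cC$ in each factor of $A$. We get an exact sequence
\begin{equation}\label{H3seq}
0\to H^3(A)\to\bigoplus_PH^3(A_P)\xrightarrow{\ \rho\ }\bigoplus_{\theta\in\Theta(A)}Q_\theta\to0,
\end{equation}
whose last term is the cokernel of $\bigoplus_\eta H^3(A_\eta)\to\bigoplus_\wp H^3(A_\wp)$. It is compatible with corestrictions, since these commute with base change. If $\theta$ lies over $\eta$, the induced map $Q_\theta\to Q_\eta$ is onto by \ref{CD}, hence bijective. Choose a generator of each $Q_\eta$ and transport it to the $Q_\theta$ by these bijections. The last term of \eqref{H3seq} becomes $\F_\ell[\Theta(A)]$, and by transitivity every corestriction acts on it by push-forward.

\emph{Substep 3: passing to $B$.} By Lemma \ref{BH} and the sequences \eqref{H3seq} for $A$ and $A\otimes_KL$, the kernel of $\rho$ on $\bigoplus_PB(A_P)$ is $B(A)$. Let us compute the image. By \ref{WA}, the map $\bigoplus_PB(A_P)\to\bigoplus_\wp B(A_\wp)$ is onto. So the image is the sum of the images of the maps $B(F)\to Q_\theta$, where $\theta\in\Theta(A)$ and $F$ runs over the fields of the branches over $\theta$.

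If $\theta\notin\Sigma(A)$, every such $F$ contains $L$, and $B(F)=0$. If $\theta\in\Sigma(A)$, some such $F$ does not contain $L$. This follows from Chebotarev's Theorem for the residue field of $A_\theta$ when $LA_\theta/A_\theta$ is unramified; otherwise any $F$ will do, since $F/A_\theta$ is unramified. For this $F$, Lemma \ref{zero}(ii) gives $B(F)=H^3(F)$, and this group maps onto $Q_\theta$. The image is therefore $\F_\ell[\Sigma(A)]$.
\end{proof}

\subsubsection{Step 4: Cancelling the obstruction}

\begin{lemma}\label{link}
Let $\cC$ be a model and let $A$ be a finite \'etale $K$-algebra. For each $\eta$ there are a finite extension $A'/K$ with $Z(A')\neq\emptyset$ and a factor $M$ of $A'_\eta$ with the following property: for every $\theta\in\Sigma(A)$ over $\eta$, some factor of $A_\theta\otimes_{K_\eta}M$ does not contain $L$.
\end{lemma}

\begin{proof}
Let $M_1,\dots,M_r$ be the fields $A_\theta$ in question, embedded in $\overline K$ over $K_\eta$. We may assume that $r\geq1$. The sets $W_i:=G_{M_i}\setminus G_{LM_i}$ are non-empty and open in $G_{K_\eta}$, so their images in $G_{\kappa(\eta)}$ have positive measure. By \ref{Jarden}, we can choose $\tau_i\in W_i$ whose images generate a free profinite group of rank $r$ with PAC fixed field.

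Let $D_0$ be the closed subgroup generated by the $\tau_i$. It has $r$ generators, and a surjective endomorphism of a finitely generated profinite group is bijective. Hence $D_0\to G_{\kappa(\eta)}$ is injective. By \ref{PAC}, Proposition \ref{points} applies to an $\ell$-Sylow subgroup $D$ of $D_0$. We get a finite extension $A'/K$, fixed by $D$, with $Z(A')\neq\emptyset$. Set $M:=A'K_\eta$.

The $\ell$-primary component $\tau_i'$ of $\tau_i$ still lies in $W_i$, and $g_i\tau_i'g_i^{-1}\in D$ for some $g_i\in D_0$. This conjugate fixes $g_i(M_i)$ and $M$, but acts non-trivially on $L$. So the factor $g_i(M_i)M$ of $M_i\otimes_{K_\eta}M$ does not contain $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $\xi\in B(K)$, and take $\cC$, $A$ and $\alpha$ as in Proposition \ref{local}. Write $\rho(\alpha)=\sum_{\theta\in\Sigma(A)}n_\theta[\theta]$. Since $N_{A/K}(\alpha)$ comes from $B(K)$, Proposition \ref{rec} shows that
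\begin{equation}\label{sumzero}
\sum_{\theta\text{ over }\eta}n_\theta=0\qquad\text{for every }\eta.
\end{equation}

Let $A'$ be the product over all $\eta$ of the fields given by Lemma \ref{link}, and set $A'':=A\otimes_KA'$. Then $Z(A')\neq\emptyset$. Moreover, for each $\eta$ there is $\theta'_\eta\in\Theta(A')$ such that every $\theta\in\Sigma(A)$ over $\eta$ has a lift $\tilde\theta\in\Sigma(A'')$ lying over $\theta'_\eta$. Since $\rho$ is onto, we can choose $\beta\in\bigoplus_PB(A''_P)$ with $\rho(\beta)=\sum_\theta n_\theta[\tilde\theta]$. Put
\[a:=\alpha-N_{A''/A}(\beta),\qquad a':=N_{A''/A'}(\beta).\]
We have $\rho(a)=0$ by construction, and $\rho(a')=0$ by \eqref{sumzero}. Hence $a\in B(A)$ and $a'\in B(A')$. The equality
\[\xi=N_{A/K}(a)+N_{A'/K}(a')\]
holds in $\bigoplus_PB(K_P)$, and therefore in $B(K)$. Since $Z$ has points over $A$ and over $A'$, the theorem follows.
\end{proof}

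\subsection{Proof of the Main Theorem}\label{sec end}

We no longer assume that $\mu_\ell\subset k$.

\begin{corollary}\label{cor}
Let $Z$ be a projective $K$-scheme and let $\ell$ be a prime not dividing $\chi(Z)$. Then $\K(K)/N_2(Z/K)$ is killed by an integer prime to $\ell$.
\end{corollary}

\begin{proof}
Choose a finite Galois extension $K'/K$ containing $\mu_\ell$ with $Z(K')\neq\emptyset$. Let $K_0$ be the fixed field of an $\ell$-Sylow subgroup of $\mathrm{Gal}(K'/K)$. Then $\mu_\ell\subset K_0$, and there is a tower $K_0\subset K_1\subset\dots\subset K_m=K'$ of cyclic extensions of degree $\ell$. The Euler characteristic is invariant under field extensions, so Theorem \ref{key} over $k(\mu_\ell)$ gives
\[\K(K_i)=N_{K_{i+1}/K_i}(\K(K_{i+1}))+N_2(Z/K_i)\qquad(0\leq i<m).\]
We have $N_2(Z/K_m)=\K(K_m)$, and the norm sends $N_2(Z/K_{i+1})$ into $N_2(Z/K_i)$. By descending induction, $N_2(Z/K_0)=\K(K_0)$. Taking norms down to $K$, we see that $[K_0:K]$ kills $\K(K)/N_2(Z/K)$.
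\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $1\leq d\leq n$, the sheaf $\cO_{\mathbb{P}^n}(-d)$ has no cohomology. A hypersurface $Z\subset\mathbb{P}^n_K$ of degree $d$ therefore satisfies $\chi(Z)=\chi(\mathbb{P}^n_K)=1$. Corollary \ref{cor} applies to every prime $\ell$, and so $N_2(Z/K)=\K(K)$.
\end{proof}

\begin{remark}
Besides its two main theorems, \cite{ILA} states explicit exponents for norm quotients of arbitrary proper varieties (Theorems 3.1 and 4.8 there). Corollary \ref{cor} only restricts the primes that can occur, and we make no claim about those exponents.
\end{remark}

\begin{remark}
There is a further reason to avoid the Tate--Shafarevich groups of \cite{ILA}. Lemma 3.12 of the arXiv version asserts that, for $\Z$-coefficients in degree $2$, restriction on these groups is surjective along unramified extensions of $k$. The group in question is $(\Q/\Z)^c$, where $c$ is the first Betti number of the reduction graph, and the proof takes $c$ to be unchanged by such extensions. This appears to need an extra hypothesis. For an elliptic curve with non-split reduction of type $\mathrm{I}_4$, the graph is a path over $k$ and becomes a cycle over the unramified quadratic extension. The proof above does not depend on any statement of \cite{ILA}.
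\end{remark}

\end{document}
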